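# Chromatic number in time $2^{n-\Omega(n^{1/3}/\log n)}$, without the asymptotic rank conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Björklund, Curticapean, Husfeldt, Kaski and Pratt improved the $2^n\mathrm{poly}(n)$ bound for chromatic number under the asymptotic rank conjecture, which has since been reported false. We give an unconditional deterministic algorithm with running time $2^{n-\Omega(n^{1/3}/\log n)}$. To our knowledge, this is the first superpolynomial improvement over $2^n$ for general graphs. We also show that a $(2-\varepsilon)^n$ bound for chromatic number follows from any such bound for Set Cover.

## 1. Introduction

### Previous results

Björklund, Husfeldt and Koivisto [2] compute the chromatic number $\chi(G)$ of an $n$-vertex graph in time $2^n\mathrm{poly}(n)$. This has remained the best unconditional bound for general graphs (see the account in [12]).

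Björklund, Curticapean, Husfeldt, Kaski and Pratt [1] obtained deterministic time $O(1.99982^n)$ under Strassen's asymptotic rank conjecture, by way of three-way partitioning. That route now appears closed. As reported in [4, §1.3], OpenAI has given a counterexample to the conjecture, and Liu has proved that the balanced three-way partitioning tensor itself has asymptotic rank at least $2^{n-O(\log n)}$.

Unconditional improvements are known in special cases.

- **Restricted graphs.** Exponential savings are known for graphs of bounded degree [3], graphs with linearly many vertices of bounded degree [13], and, for a fixed number of colors, almost regular graphs [14].
- **Few colors.** Zamir [15] and Pratt [12] solve $k$-coloring in time $(2-\varepsilon_k)^n$ for each fixed $k$. The saving in Pratt's analysis is exponentially small in $k$. The announced refutations of the Exponential Time Hypothesis [5, 11] give time $2^{o(n)}$ for fixed $k$.
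- **Many small sets.** Set Cover admits exponential savings when the solution has linear size [10]. It can now be solved in time $2^{o(n)}$ for sets of bounded size [4, 7], and for sets of size $o(\log n)$ [4]. A fixed exponential saving is known for sets of size at most $0.0169\log_2 n$ [4].

### New results

All our algorithms are deterministic and use exponential space. None relies on the 2026 results above.

**Theorem 1.** The chromatic number of an $n$-vertex graph can be computed in time $2^{n-\Omega(n^{1/3}/\log n)}$.

**Theorem 2.** There is an absolute constant $c>0$ such that, given $G$ and $2\le k\le n$, one can decide whether $G$ is $k$-colorable in time $2^{(1-c/(k^2\log^3k))n}\mathrm{poly}(n)$.

For fixed $k$, the results of [5, 11] are stronger than Theorem 2. Its interest is that $k$ may grow with $n$, even polynomially.

**Theorem 3.** For every $\alpha>0$ there are $\varepsilon>0$ and an $O((2-\varepsilon)^n)$-time algorithm that outputs an upper bound on $\chi(G)$. The bound is exact whenever some optimal coloring has a class of size at least $\alpha n$.

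**Corollary 4.** Suppose that, for some $\delta,\varepsilon>0$, Set Cover with $n$ elements and $m$ sets of size at most $\delta n$ can be solved in time $(2-\varepsilon)^n\mathrm{poly}(n,m)$. Then chromatic number can be computed in time $O((2-\varepsilon')^n)$ for some $\varepsilon'>0$.

The asymptotic rank conjecture implies the hypothesis of Corollary 4 [1, Theorem 2]. The corollary therefore recovers an exponential saving, with an unspecified constant, from a weaker hypothesis that remains open.

We do **not** prove an unconditional $(2-\varepsilon)^n$ bound for all graphs. The saving in Theorem 1 is superpolynomial but subexponential.

### Method and credit

Trimmed Möbius inversion [3] computes $\chi(G[X])$ for all $X$ in a downward closed family, in time essentially linear in the size of the family. We construct a small family that contains both sides of some bipartition of the classes of an optimal coloring.

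The new ingredient is in Section 3. Since no edge lies inside a color class, some nearly balanced bipartition of the classes cuts slightly more than half of the edges. We show that this small excess can be detected on *every subset* of either side.

The remaining cases adapt known ideas:

- excluding closed neighborhoods [3];
- finding a gap in a degree sequence [6, 13];
- guessing a few colors to create lists [12, 13];
- using the freedom to reorder many small classes [8, 10].

## 2. Tests

Let $G=(V,E)$ have $n$ vertices, and let $N[v]$ denote the closed neighborhood of $v$. We assume that $n$ exceeds a sufficiently large constant.

Our only probabilistic tool is McDiarmid's inequality [9]. Let $Y\subseteq V$ be uniformly random, and suppose that adding or removing $v$ changes $f(Y)$ by at most $c_v$. Then, for $r>0$,

$$\Pr[f(Y)\le \mathbb Ef-r]\le\exp\Bigl(-2r^2\Big/\sum_v c_v^2\Bigr).\tag{1}$$

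A *test* is a property of subsets of $V$ that can be decided in polynomial time. Its *density* is the fraction of subsets that pass it. A test *accepts* $X$ if every subset of $X$, including $X$ itself, passes it.

A collection of tests *splits* a coloring if there is a union $X$ of color classes such that

- some test accepts $X$, and
- some test accepts $V\setminus X$, or $V\setminus X$ is a single color class.

**Lemma 5.** Given $N$ tests whose densities sum to $p$, one can compute in time $(N+p2^n)\mathrm{poly}(n)$ an upper bound on $\chi(G)$. The bound is exact if the tests split an optimal coloring.

*Proof.* A test accepts $Y$ exactly when $Y$ passes and $Y\setminus\{v\}$ is accepted for every $v\in Y$. So we can list its accepted sets in order of size, in polynomial time per set. Let $\mathcal D$ be the union of these lists. It is downward closed, and $|\mathcal D|\le p2^n$.

We now follow [3]. Let $i(Y)$ count the independent subsets of $Y$, including the empty set. Compute it on $\mathcal D$ by the recurrence $i(Y)=i(Y\setminus\{v\})+i(Y\setminus N[v])$, for $v\in Y$. By inclusion–exclusion, $G[X]$ is $r$-colorable exactly when

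$$\sum_{Y\subseteq X}(-1)^{|X\setminus Y|}\,i(Y)^r>0 .$$

To obtain all these sums, start from $f=i^r$. For each $v$ in turn, replace $f(X)$ by $f(X)-f(X\setminus\{v\})$ for all $X\in\mathcal D$ containing $v$. Doing this for $r=1,\dots,n$ gives $\chi(G[X])$ for every $X\in\mathcal D$.

Output the minimum of $\chi(G[X])+\chi(G[V\setminus X])$ over all $X\in\mathcal D$ whose complement is independent or lies in $\mathcal D$. Output $n$ if there is no such $X$. Every candidate value is at least $\chi(G)$, with equality when $X$ is a union of classes of an optimal coloring. ∎

Each collection constructed below has at most $2^{n/2}\mathrm{poly}(n)$ tests, each generated in polynomial time. So only the total density will matter.

For the analysis, fix an optimal coloring $S_1,\dots,S_{\chi(G)}$ whose size vector is lexicographically largest, and call it *canonical*. Its class sizes are nonincreasing, and $S_1$ is as large as any class of any optimal coloring. Moreover,

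$$\text{every }v\in S_l\text{ has a neighbor in }S_i\text{ for every }i<l,\tag{2}$$

since otherwise we could move $v$ to $S_i$.

## 3. The quadratic test

Let $H$ be a subgraph of $G$ on vertex set $V$, with $m\ge1$ edges and degrees $d_v$. For $x\in\mathbb R^V$ put

$$\Phi(x)=\frac1m\sum_{uv\in E(H)}x_ux_v,\qquad t(x)=\frac1{2m}\sum_v d_vx_v .$$

Expanding the product gives

$$\Phi\bigl(x-t(x)\mathbf 1\bigr)=\Phi(x)-t(x)^2.\tag{3}$$

For $X\subseteq V$ let $a(X)=\frac1{2m}\sum_{v\in X}d_v$. Write $a_i=a(S_i)$ and $\beta^2=\sum_i a_i^2$. A *class signing* is a vector in $\{\pm1\}^V$ that is constant on each color class. Throughout, $\gamma=1/48$.

**Lemma 6.** Some class signing $z'$ satisfies $\Phi(z')+\gamma|t(z')|\le-\beta^2/16$.

*Proof.* No edge lies inside a class. Hence a uniformly random class signing has $\mathbb E\Phi=0$ and $\mathbb Et^2=\beta^2$.

Choose a class signing $z$ that minimizes $F=\Phi-t^2/2$. Put $\tau=|t(z)|\le1$ and $q=\tau^2-\Phi(z)$. Then

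$$F(z)=-q+\tau^2/2\le-\beta^2/2,$$

so $q\ge\beta^2/2>0$.

Let $x=(z-t(z)\mathbf 1)/(1+\tau)$. This vector takes a constant value $x_i\in[-1,1]$ on $S_i$. It satisfies $t(x)=0$ and, by (3), $\Phi(x)=-q/(1+\tau)^2$. Also $|x_i|\ge(1-\tau)/(1+\tau)$, so $1-x_i^2\le4\tau$.

Draw a class signing $z'$ by giving each $S_i$ an independent sign with mean $x_i$. Again because no edge lies inside a class,

$$\mathbb E\Phi(z')=-\frac q{(1+\tau)^2},\qquad \mathbb E\,t(z')^2=\sum_i a_i^2(1-x_i^2)\le4\tau\beta^2 .$$

By the minimality of $z$ and the inequality $(1+\tau)^{-2}\ge1-2\tau$,

$$-q+\tau^2/2\le\mathbb EF(z')\le\mathbb E\Phi(z')\le-q+2\tau q .$$

Thus $\tau\le4q$. Together with $\beta^2\le2q$, this gives $\mathbb E\,t(z')^2\le32q^2$, and so $\mathbb E|t(z')|\le6q$. Finally,

$$\mathbb E\bigl[\Phi(z')+\gamma|t(z')|\bigr]\le-\frac q4+\frac q8\le-\frac{\beta^2}{16}.\qquad∎$$

Put $\Psi=\Phi+\gamma t$. When the degrees are large, $\Psi$ is increasing in almost every coordinate at a typical point. The next definition corrects for the exceptions.

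For $Y\subseteq V$, let $\sigma^Y$ be $+1$ on $Y$ and $-1$ elsewhere. Define

$$h_v(Y)=\frac{\gamma d_v}2+\sum_{u:\,uv\in E(H)}\sigma^Y_u,\qquad \Psi^*(Y)=\Psi(\sigma^Y)-\frac2m\sum_v\max\{0,-h_v(Y)\}.$$

**Lemma 7.** Let $0<\theta\le1$. Suppose every nonzero degree of $H$ lies between $20000\ln(8/\theta)$ and $D$. Then the test "$\Psi^*(Y)\le-\theta$" accepts every $X$ with $\Psi(\sigma^X)\le-\theta$. Its density is at most $\exp(-\theta^2m/(196D))$.

*Proof.* Let $Y\subseteq X$ and $R=X\setminus Y$, so that $\sigma^X=\sigma^Y+2\cdot\mathbf 1_R$. Expanding gives

$$m\Psi(\sigma^X)=m\Psi(\sigma^Y)+2\sum_{v\in R}h_v(Y)+4|E(H[R])|\ \ge\ m\Psi^*(Y).$$

This proves the first claim.

Now let $Y$ be uniformly random. Then $\mathbb E\Psi(\sigma^Y)=0$. If $d_v>0$, then (1) gives

$$\Pr[h_v(Y)<0]\le e^{-\gamma^2d_v/8}\le\theta/8,$$

because $8/\gamma^2<20000$. Since $-h_v(Y)\le d_v$ always holds,

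$$\mathbb E\Psi^*(Y)\ge-\frac2m\sum_v d_v\cdot\frac\theta8=-\frac\theta2 .$$

Adding or removing a vertex $u$ changes $m\Phi$ by at most $2d_u$, and changes $m\gamma t$ by at most $d_u$. It changes $d_u$ of the values $h_v$, each by $2$. So it changes $\Psi^*$ by at most $7d_u/m$. The squares of these bounds sum to at most $98D/m$. Apply (1) with $r=\theta/2$. ∎

Lemma 6 is weak when $\beta$ is small. In that case the large classes meet few edges of $H$, and linear tests suffice.

**Lemma 8.** Let $0<\mu\le1$, let $j\ge1$ be an integer, and put $\theta=\mu^2/(1024j)$. Suppose $H$ satisfies the degree condition of Lemma 7. Then there are three tests, each of density at most $\exp(-\theta^2m/(196D))$, that split the canonical coloring whenever its first $j$ classes cover at least $\mu n$ vertices.

*Proof.* The tests are

$$\Psi^*(Y)\le-\theta,\qquad a(Y)\le\tfrac12-\tfrac\mu8,\qquad |Y|\le\bigl(\tfrac12-\tfrac\mu8\bigr)n .$$

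We have $\sum_v d_v^2\le2mD$ and $n\ge2m/D$. By (1), the last two tests therefore have density at most $\exp(-\mu^2m/(16D))$, which is within the claimed bound.

*Case 1: $\beta^2\ge\mu^2/(64j)$.* The signing of Lemma 6 satisfies both $\Psi(z')\le-\theta$ and $\Psi(-z')\le-\theta$. By Lemma 7, the first test accepts both of its sides.

*Case 2: $\beta^2<\mu^2/(64j)$.* Let $U$ be the union of the first $j$ classes, and write $|U|=\nu n$, where $\nu\ge\mu$. By Cauchy–Schwarz, $a(U)\le\beta\sqrt j<\mu/8$. Also, every $a_i$ is less than $\mu/8$.

If $\nu\ge\frac12+\frac\mu8$, take $X=U$. Otherwise, form $X$ from $U$ by adding the other classes in nondecreasing order of $a_i/|S_i|$, stopping as soon as $|X|\ge(\frac12+\frac\mu8)n$. Let $P$ be the union of the added classes except the last. By the choice of order,

$$a(P)\le\frac{|P|}{|V\setminus U|}\le\frac{\frac12+\frac\mu8-\nu}{1-\nu}=\frac12-\frac{\frac\nu2-\frac\mu8}{1-\nu}\le\frac12-\frac{3\mu}8 .$$

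So in both situations $a(X)\le\frac12-\frac\mu8$. The second test accepts $X$, and the third accepts $V\setminus X$. ∎

## 4. Finding the subgraph

If we cannot find a suitable $H$, then most vertices have few neighbors outside a small set.

**Lemma 9.** Let $\mu,\eta\in(0,1]$, let $j\ge1$ be an integer, and put

$$\theta=\frac{\mu^2}{1024j},\qquad d=\Bigl\lceil\frac{80000}{\eta}\ln\frac8\theta\Bigr\rceil .$$

Let $\Delta\ge d$ be an integer. In polynomial time we can find one of the following.

1. Three tests of total density at most $3\exp(-\theta^2\eta dn/(1568\Delta))$. They split the canonical coloring whenever its first $j$ classes cover at least $\mu n$ vertices.
2. Sets $Z,B\subseteq V$ with $|Z|\le dn/\Delta$ and $|B|<\eta n$, such that every $v\notin B$ has fewer than $d$ neighbors outside $Z$.

*Proof.* Scan the vertices once, drawing arcs as follows. At all times, $Z$ is the set of vertices that have received $\Delta$ arcs. If the current vertex has at least $d$ neighbors outside $Z$, put it in $B$ and draw arcs from it to $d$ of those neighbors.

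At the end, $|Z|\Delta\le dn$. Since $Z$ only grows, every $v\notin B$ has fewer than $d$ neighbors outside $Z$. If $|B|<\eta n$, we have outcome 2.

Otherwise, the arcs form an undirected graph with at least $\eta dn/2$ edges and maximum degree at most $2\Delta$. While some vertex has positive degree below $\eta d/4$, delete its edges. This removes at most $\eta dn/4$ edges in total. The remaining graph $H$ has $m\ge\eta dn/4$ edges, and its nonzero degrees lie in $[\eta d/4,\,2\Delta]$. Lemma 8 with $D=2\Delta$ gives outcome 1. ∎

## 5. One large class

**Proposition 10.** For every fixed $\alpha\in(0,1]$, we can construct tests of total density $e^{-\Omega_\alpha(n)}$ that split the canonical coloring whenever $|S_1|\ge\alpha n$.

*Proof.* Apply Lemma 9 with $\mu=\alpha$, $j=1$ and $\eta=\alpha/8$. These values determine $d$. Take

$$M=\lceil8d^22^d/\alpha\rceil,\qquad J=\lceil d/\eta\rceil,\qquad\Delta=M^J.$$

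All of these are constants, so outcome 1 proves the claim. Assume outcome 2.

*A gap in the loads.* Define the *load* of a vertex $u$ as the number of $v\notin B$ with $u\in N[v]\setminus Z$. Each such set $N[v]\setminus Z$ has at most $d$ elements, so the total load is at most $dn$.

Hence, for some $Q\in\{1,M,\dots,M^{J-1}\}$, the vertices with load in $(Q,MQ]$ have total load at most $\eta n$. Let $B'$ consist of $B$ and every $v\notin B$ for which $N[v]\setminus Z$ contains such a vertex. Let $Z'$ consist of $Z$ and every vertex of load greater than $MQ$. Then

$$|B'|\le\frac{\alpha n}4,\qquad |Z'|\le\frac{2dn}{MQ}\le\rho n,\qquad\text{where }\ \rho=\frac{\alpha2^{-d}}{4dQ}\le\frac\alpha4 .$$

*The tests.* For each $I\subseteq Z'$, let $U_I$ be the set of vertices outside $B'\cup Z'$ with no neighbor in $I$. If $|U_I|\ge\alpha n/2$, create the test

$$\text{“}Y\text{ contains none of the sets }N[v]\setminus Z'\text{ with }v\in U_I\text{.”}$$

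These sets are nonempty and have size at most $d$. Each vertex lies in at most $Q$ of them. A greedy choice therefore gives at least $\alpha n/(2dQ)$ pairwise disjoint ones, so the test has density at most

$$(1-2^{-d})^{\alpha n/(2dQ)}\le e^{-2\rho n}.$$

There are at most $2^{\rho n}$ tests, and their total density is at most $e^{-\rho n}$. Since $Q\le\Delta$, the number $\rho$ is bounded below by a positive constant.

*Splitting.* Suppose $|S_1|\ge\alpha n$, and take $I=S_1\cap Z'$. Then $U_I\supseteq S_1\setminus(B'\cup Z')$, so $|U_I|\ge\alpha n/2$ and the test for $I$ exists.

By (2), every closed neighborhood meets $S_1$. For $v\in U_I$, the set $N[v]$ misses $I$, so $N[v]\setminus Z'$ meets $S_1$. The test therefore accepts $V\setminus S_1$, whose complement is a single class. ∎

## 6. No large class

For an integer $j\ge1$, let $d(j)$ be the value of $d$ in Lemma 9 for $\mu=1/2$ and $\eta=1/100$. Put $g(j)=1000\,d(j)$. Since $g(j)=O(\log(2j))$, there is an absolute constant $j_0\ge50$ such that $j\ge100\,g(j)$ for all $j\ge j_0$. Fix

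$$\alpha_0=\frac1{2j_0}\le\frac1{100}.$$

Suppose $|S_1|<\alpha_0n$. Define the *index* of the canonical coloring as the least $j$ such that $S_1,\dots,S_j$ cover at least $n/2$ vertices. Call these the *head classes*, and call the others the *tail classes*. Let $T$ be the union of the tail classes. The head has fewer than $0.51n$ vertices, so

$$j\ge j_0,\qquad 0.49n\le|T|\le0.5n,\qquad\text{every tail class has size at most }n/j.\tag{4}$$

The next two propositions handle small and large index, respectively.

**Proposition 11.** Given $j_0\le j\le k\le n$, we can construct tests of total density at most

$$\mathrm{poly}(n)\exp\Bigl(-\Omega\Bigl(\frac n{j^2\log^3k}\Bigr)\Bigr)$$

that split the canonical coloring whenever $\chi(G)\le k$, $|S_1|<\alpha_0n$, and the index is $j$. The implied constants are absolute.

*Proof.* Write $d=d(j)$ and $g=g(j)$. Apply Lemma 9 with $\mu=1/2$, $\eta=1/100$ and $\Delta=\lceil25g^2d\ln k\rceil$. In outcome 1, the total density is at most $3\exp(-\Omega(n/(j^2g^2\log k)))$, as required.

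Assume outcome 2. Put $\ell=n/g$, and note that $n/j\le\ell/100$.

*The tests.* For each map $c:Z\to\{1,\dots,k\}$ and each $v\notin B$, let $L_c(v)$ consist of the $d$ smallest positive integers that $c$ does not assign to a neighbor of $v$. For each residue $r$ modulo $g$, put

$$W_{c,r}=\{v\notin B:\ L_c(v)\text{ contains a number congruent to }r\}.$$

Create the test $|Y|\le n/2-\ell/5$ and, for all $c$ and $r$, the test

$$|Y\cap W_{c,r}|\le|W_{c,r}|/2-\ell/5 .$$

By (1), each test has density at most $\exp(-2n/(25g^2))$. The number of maps $c$ is $k^{|Z|}\le\exp(n/(25g^2))$. So the total density is at most $(g+1)\exp(-n/(25g^2))$, which is within the claimed bound.

*The lists contain the true colors.* Let $c$ be the restriction of the canonical coloring to $Z$. Suppose $v\notin B$ has color $l$. No neighbor of $v$ has color $l$, and by (2) every smaller color appears on a neighbor of $v$. Fewer than $d$ of these neighbors lie outside $Z$. So at most $d-1$ colors smaller than $l$ are absent from the neighbors of $v$ in $Z$. Hence $l\in L_c(v)$.

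*Choosing a residue.* Let $A_r$ be the union of the tail classes $S_i$ with $i\equiv r\pmod g$. Class sizes are nonincreasing, so the sizes of any two sets $A_r$ differ by at most $n/j$. By (4),

$$0.48\ell\le|A_r|\le0.51\ell .$$

We have $\sum_r|W_{c,r}|\le dn$ and $\sum_r|A_r\cap B|\le n/100$. By Markov's inequality, some $r$ satisfies both

$$|W_{c,r}|\le3d\ell\qquad\text{and}\qquad|A_r\cap B|\le0.03\ell.$$

Put $A=A_r$ and $W=W_{c,r}$. Since $A\setminus B\subseteq W$, we have $|A\cap W|\ge0.45\ell$.

Among the other $g-1$ sets $A_{r'}$, take the two that meet $W$ least, and call their union $A'$. Then

$$|A'|\ge0.96\ell,\qquad|A'\cap W|\le\frac{6d\ell}{g-1}\le0.01\ell .$$

*Splitting.* Distribute the classes outside $A\cup A'$ into two bins, head classes first, always adding to the currently smaller bin. After the head classes, the bin sizes differ by at most $|S_1|<0.01n$.

The remaining tail classes have total size at least $0.49n-1.53\ell>0.01n$. While the difference exceeds $n/j$, each of them reduces it by its full size. Once the difference is at most $n/j$, it stays so. The final difference is therefore at most $n/j\le\ell/100$.

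Let $X$ be the union of $A'$ and the bin that contains fewer vertices of $W$. Then

$$|X|\ge\frac n2+\frac{|A'|-|A|}2-\frac\ell{200}\ge\frac n2+\frac\ell5,$$

$$|X\cap W|\le\frac{|W|-0.45\ell}2+0.01\ell\le\frac{|W|}2-\frac\ell5 .$$

So the test for $(c,r)$ accepts $X$, and the size test accepts $V\setminus X$. ∎

**Proposition 12.** Given an integer $K$ with $200\le K\le n$, we can construct at most $n+1$ tests, each of density $e^{-\Omega(K)}$. They split the canonical coloring whenever $|S_1|<\alpha_0n$ and the index exceeds $K$.

*Proof.* Put $b=\lfloor K/200\rfloor$. Partition $V$ arbitrarily into blocks with sizes between $b$ and $2b$. Create the test $|Y|\le0.3n$ and, for each block $C$, the test $|Y\cap C|\le0.3|C|$. By (1), each test has density at most $e^{-0.08b}$.

By (4), some block $C$ satisfies $|C\cap T|\ge0.49|C|$. Divide the head classes into two bins whose sizes differ by at most $|S_1|$. Each bin has at least $0.245n$ vertices, and one of them contains at most $0.255|C|$ vertices of $C$.

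Let $X$ be the union of that bin and all tail classes that miss $C$. Then the test for $C$ accepts $X$.

The tail classes that meet $C$ have total size at most $2b\cdot n/K\le0.01n$. Hence $|X|\ge0.245n+0.48n>0.7n$, and the size test accepts $V\setminus X$. ∎

## 7. Proofs of the main results

**Proof of Theorem 1.** Put $K=\lfloor n^{1/3}/\ln n\rfloor$. Take the union of the following collections:

- the tests of Proposition 10 with $\alpha=\alpha_0$;
- the tests of Proposition 11 with $k=n$, for every $j$ with $j_0\le j\le K$;
- the tests of Proposition 12.

If $|S_1|\ge\alpha_0n$, the first collection splits the canonical coloring. Otherwise the second or the third does, according to whether the index is at most $K$. The total density is at most

$$e^{-\Omega(n)}+\mathrm{poly}(n)\Bigl(e^{-\Omega(n/(K^2\log^3n))}+e^{-\Omega(K)}\Bigr)=e^{-\Omega(n^{1/3}/\log n)}.$$

Lemma 5 now computes $\chi(G)$ in the stated time. ∎

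**Proof of Theorem 2.** Use Proposition 10 with $\alpha=\alpha_0$, and Proposition 11 for every $j$ with $j_0\le j\le k$. The total density is at most $\mathrm{poly}(n)\,e^{-\Omega(n/(k^2\log^3k))}$.

If $\chi(G)\le k$, then either $|S_1|\ge\alpha_0n$ or the index is at most $k$, so these tests split the canonical coloring. Hence the upper bound computed by Lemma 5 is at most $k$ exactly when $G$ is $k$-colorable. ∎

**Proof of Theorem 3.** We may assume $\alpha\le1$. If some optimal coloring has a class of size at least $\alpha n$, then $|S_1|\ge\alpha n$. Apply Proposition 10 and Lemma 5. ∎

**Proof of Corollary 4.** For $0<\alpha\le\min\{\delta,1/2\}$, there are at most $(e/\alpha)^{\alpha n}$ vertex sets of size at most $\alpha n$. Choose $\alpha$ so small that we can list the independent sets of this size, and solve Set Cover on them, in time $O((2-\varepsilon/2)^n)$.

The minimum cover size is an upper bound on $\chi(G)$. It is exact if some optimal coloring has all classes of size at most $\alpha n$. Otherwise, the bound from Theorem 3 is exact. Output the smaller of the two bounds. ∎
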